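\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cl}[1]{\langle #1 \rangle}
\newcommand{\Cs}{{$C^*$-al\-ge\-bra}}

\begin{document}

\title{Self-absorbing $C^*$-algebras and the Jiang--Su algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
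\maketitle

\begin{abstract} \noindent
We show that a unital, simple, separable, nuclear \Cs{} $\D \ne \C$ with $\D \cong \D \otimes \D$ absorbs the Jiang--Su algebra $\cZ$. Nothing is assumed about the isomorphism, the traces or the UCT, and neither simplicity nor nuclearity can be omitted. This removes strong self-absorption from the characterizations of $\cZ$ by R\o rdam and Winter. For instance, $\cZ$ is the only unital \Cs{} which is absorbed by all UHF algebras and which itself absorbs some unital \Cs{} other than $\C$. The proof rests on a result of independent interest: the tensor product of three unital, simple, separable, nuclear \Cs s is $\cZ$-stable as soon as their units are divisible in a weak sense.
\end{abstract}

\section{Introduction}

The Jiang--Su algebra $\cZ$ of \cite{JS} marks the boundary of the classification theory of simple nuclear \Cs s, and much work has gone into describing it by abstract properties. Such descriptions have been sought among the \emph{strongly self-absorbing} \Cs s of \cite{TW}. These are the separable unital algebras $\D \ne \C$ with an isomorphism $\D \to \D \otimes \D$ that is approximately unitarily equivalent to $d \mapsto d \otimes 1$. R\o rdam and Winter proved that a strongly self-absorbing $\D$ is isomorphic to $\cZ$ if it has stable rank one, its unit is almost divisible in the Cuntz semigroup, and it is absorbed by all UHF algebras \cite[Theorem~5.5]{RW}. They reached the same conclusion when $\D$ has finite decomposition rank and is $KK$-equivalent to $\C$ \cite[Theorem~7.6]{RW}.

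Both theorems have since been sharpened. Winter showed that all strongly self-absorbing \Cs s are $\cZ$-stable \cite{Win}, which makes stable rank and divisibility redundant in the first. By \cite{TWW}, finite decomposition rank can be weakened to finiteness in the second. Dadarlat and Toms proved that an infinite tensor power is $\cZ$-stable if it contains a unital subhomogeneous algebra without characters \cite{DT}, and a recent preprint of OpenAI \cite{OAI1} obtains this for the infinite tensor power of any unital separable \Cs{} without characters. In all these results the algebra is an \emph{infinite} tensor product, so that its tail factors provide central sequences.

Call a unital \Cs{} $\D \ne \C$ \emph{self-absorbing} if $\D \cong \D \otimes \D$. Such an algebra need not be an infinite tensor power (Remarks~\ref{rem:final}), and it may have no useful central sequences at all (Example~\ref{ex:nonnuclear}). Our main result, Theorem~\ref{thm:main}, says that \emph{every simple, separable, nuclear, self-absorbing \Cs{} is $\cZ$-stable}. Strongly self-absorbing algebras are simple and nuclear, so this contains Winter's theorem. We allow arbitrary trace simplices and do not use the UCT; as far as we know, the result is new even for algebras with a unique trace. Examples show that it fails without simplicity and without nuclearity.

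As a consequence, $\cZ$ can be characterized with no reference to approximate unitary equivalence (Theorem~\ref{thm:char}). It is the smallest simple, separable, nuclear, self-absorbing \Cs, in the sense that all the others absorb it. It is the only one of them which has a unique trace and is $KK$-equivalent to $\C$. Finally, of the four conditions in \cite[Theorem~5.5]{RW}, the first three can together be replaced by the requirement that $\D \cong \D \otimes E$ for \emph{some} unital \Cs{} $E \ne \C$.

A self-absorbing algebra splits into any finite number of factors, but the position of a given finite set relative to these factors is beyond our control. We therefore need a theorem about a fixed number of factors. We show that \emph{if the units of two separable nuclear \Cs s with traces satisfy a weak form of the divisibility condition of \cite{RW}, then their tensor product has uniform property $\Gamma$} (Theorem~\ref{thm:gamma}). In the simple case, \emph{a third such factor makes the product $\cZ$-stable} (Theorem~\ref{thm:three}). This applies to any three simple, separable, nuclear \Cs s that contain $\cZ$ unitally. A precedent is the theorem of Elliott and Niu that the tensor square of the \Cs{} of a minimal homeomorphism of an infinite compact metric space is $\cZ$-stable \cite{EN}. Uniform property $\Gamma$ is not automatic, by a recent example of Toms \cite{Toms}. It follows from strict comparison by OpenAI's solution of the Toms--Winter conjecture \cite{OAI2}, but no comparison is available to us in advance. Our proofs do not use \cite{OAI1,OAI2}.

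The key step is a rounding procedure. Nuclearity turns a division of the unit into an approximately central partition of unity whose members have small rank, but may be far from projections. We cut each member at a random spectral level, in the spirit of Connes \cite{Connes}, and add up the pieces. For any one trace the sum is, on average, close to a central projection. The difficulty is to make a single choice that works for all traces. In a tensor product of two algebras there are $k^2$ random levels, whereas the traces give rise to only $\exp(O(k \log k))$ essentially different tests. The count resembles the one behind the two-source extractors of Chor and Goldreich \cite{CG}. To pass from property $\Gamma$ to $\cZ$-stability we use the method of Matui and Sato \cite{MS}, in the form given to it in \cite{HO}.

Here is the plan. Section~\ref{sec:background} collects the results we quote. In Section~\ref{sec:div} we divide the unit of a self-absorbing algebra, and Section~\ref{sec:gamma} contains the rounding argument. The absorption theorems and the counterexamples are in Section~\ref{sec:stable}, and the characterizations of $\cZ$ are in Section~\ref{sec:char}. Two things remain open: whether two factors suffice in Theorem~\ref{thm:three}, and, as before, whether the UCT is needed to recognize $\cZ$ from its $K$-theory.

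\section{Some preliminary results}
\label{sec:background}

Tensor products are minimal, UHF algebras are infinite dimensional, and a \emph{trace} is a tracial state. We write $T(A)$ for the set of traces on $A$. When a trace $\tau$ is understood, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the associated seminorms, and $d_\tau(a) = \lim_n \tau(a^{1/n})$. The extreme traces on a tensor product $A \otimes B$ of unital \Cs s are product traces $\tau_1 \otimes \tau_2$, so $T(A \otimes B)$ is the closed convex hull of the product traces.

Our notation for Cuntz comparison $\precsim$, the Cuntz semigroup $W(A)$ and its elements $\cl{a}$ is that of \cite{Ror92,Ror04}. We have $\cl{a+b} \le \cl{a}+\cl{b}$, with equality if $a \perp b$, and $\|a-b\| < \ep$ implies $(a-\ep)_+ \precsim b$. The formula $\cl{a} \otimes \cl{b} = \cl{a \otimes b}$ defines a map $W(A) \times W(B) \to W(A \otimes B)$ which is additive and order preserving in each variable.

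Order zero maps are always completely positive and contractive; see \cite{WZ} for their structure. If $\psi \colon M_n \to A$ has order zero, then $n\cl{\psi(e_{11})} = \cl{\psi(1)}$. We need one instance of the functional calculus for such maps. Put $\kappa(t) = \min\{2,1/t\}$, with $\kappa(0)=2$. For unital $A$, the map $\widehat\psi(x) = \kappa(\psi(1))\psi(x)$ again has order zero, and
\begin{equation} \label{eq:hat}
1-\widehat\psi(1) = 2\big((1-\psi(1)) - \tfrac12\big)_+ .
\end{equation}

\begin{lemma}[Glimm, Kirchberg; see {\cite[Proposition~4.10]{KR00}} and {\cite[Lemma~4.1.9]{Ror02}}] \label{lm:glimm}
Let $A$ and $B$ be unital \Cs s.
\begin{enumerate}
\item[(i)] If $A$ is simple and infinite dimensional, $0 \ne a \in A^+$ and $n \in \N$, then there is an order zero map $M_n \to \overline{aAa}$ of norm one.
\item[(ii)] If $0 \ne b \in (A \otimes B)^+$, then $b_1 \otimes b_2 \precsim b$ for some non-zero $b_1 \in A^+$ and $b_2 \in B^+$.
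\end{enumerate}
\end{lemma}

\noindent The next result disposes of algebras without traces, which in the unital nuclear case are not stably finite.

\begin{theorem}[Kirchberg; see {\cite[Theorems~4.1.10 and~7.2.6]{Ror02}}] \label{thm:kirchberg}
Let $A$ and $B$ be unital, simple, separable, nuclear and infinite dimensional. If one of them has no trace, then $A \otimes B$ absorbs $\mathcal O_\infty$, and hence $\cZ$.
\end{theorem}

\begin{theorem}[Hirshberg--Orovitz, {\cite[Theorem~4.1]{HO}}] \label{thm:HO}
Let $A \ne \C$ be unital, simple, separable and nuclear. Suppose that for every $n \in \N$, finite set $F \subseteq A$, $\ep>0$ and non-zero $b \in A^+$ there is an order zero map $\psi \colon M_n \to A$ such that $1-\psi(1) \precsim b$ and $\|[\psi(x),a]\| \le \ep\|x\|$ for $x \in M_n$ and $a \in F$. Then $A$ is $\cZ$-stable.
\end{theorem}

Let $A$ be unital and separable with $T(A) \ne \emptyset$, and fix a free ultrafilter $\omega$. Let $A^\omega$ be the quotient of $\ell^\infty(A)$ by the sequences with $\lim_\omega \sup_{\tau \in T(A)} \tau(a_m^*a_m) = 0$. The \emph{limit traces} on $A^\omega$ are the maps $(a_m) \mapsto \lim_\omega \tau_m(a_m)$ with $\tau_m \in T(A)$. Following \cite{CETWW}, $A$ has \emph{uniform property $\Gamma$} if for each $n$ there are projections $p_1,\dots,p_n \in A^\omega \cap A'$ with sum $1$ such that $\tau(ap_i) = \tau(a)/n$ for all $a \in A$ and all limit traces $\tau$. This rules out finite dimensional representations. It holds if $A$ is simple, nuclear and infinite dimensional with a unique trace, since $A^\omega$ is then the ultrapower of the hyperfinite II$_1$ factor.

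\begin{theorem}[Castillejos--Evington--Tikuisis--White, \cite{CETW}] \label{thm:CETW}
Let $A$ be unital and separable with $T(A) \ne \emptyset$.
\begin{enumerate}
\item[(i)] Suppose there are $0<\lambda<1$ and a projection $p \in A^\omega \cap A'$ with $\tau(ap) = \lambda\tau(a)$ for all $a \in A$ and all limit traces $\tau$. Then $A$ has uniform property $\Gamma$.
\item[(ii)] If $A$ is nuclear and has uniform property $\Gamma$, then for each $n$ there are order zero maps $\psi_m \colon M_n \to A$ such that $\|[\psi_m(x),a]\| \to 0$ for all $x \in M_n$ and $a \in A$, and such that $\sup_{\tau \in T(A)} \tau(1-\psi_m(1)) \to 0$.
\end{enumerate}
\end{theorem}

\noindent Part (i) is \cite[Proposition~2.3]{CETW}. Part (ii) is \cite[Theorem~4.6]{CETW}, combined with the lifting results recalled in Section~1 of that paper. The following case of the classification theorem is needed only for the characterizations of $\cZ$.

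\begin{theorem}[see \cite{TWW,CGSTW}] \label{thm:class}
A unital, simple, separable, nuclear, $\cZ$-stable \Cs{} $A$ with a unique trace is isomorphic to $\cZ$ if it satisfies the UCT and $(K_0(A),[1],K_1(A)) \cong (\Z,1,0)$.
\end{theorem}

\section{Divisibility in tensor powers}
\label{sec:div}

We shall work with the following condition, which is a relative of the asymptotic divisibility numbers of Robert and R\o rdam \cite{RR}.

\begin{definition} \label{def:div}
The unit of a unital \Cs{} $A$ is \emph{boundedly divisible} if there is $K \in \N$ such that for every $n \in \N$ there is $x \in W(A)$ with
\[ \cl{1} \le nx \le K\cl{1}. \]
\end{definition}

\noindent The condition of \cite[Theorem~5.5(iii)]{RW} asks for elements $x$ with $nx \le \cl{1} \le (n+1)x$. It implies ours with $K=2$, and it holds whenever $\cZ$ embeds unitally into $A$ \cite[Lemma~4.2]{Ror04}. An algebra with boundedly divisible unit has no finite dimensional representations.

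The aim of this section is to divide the unit in tensor powers of a simple \Cs. Proposition~\ref{prop:powers} below can also be deduced from the much more general \cite[Corollary~1.3]{OAI1}, but the simple case has a short direct proof. As in \cite{Win} and \cite{OAI1}, one begins by gluing commuting order zero maps. The lemma is due to Winter \cite{Win}.

\begin{lemma} \label{lm:glue}
Let $\alpha \colon M_n \to A$ and $\beta \colon M_n \to B$ be order zero maps into unital \Cs s. There is an order zero map $\gamma \colon M_n \to A \otimes B$ with $1-\gamma(1) = (1-\alpha(1)) \otimes (1-\beta(1))$.
\end{lemma}

\begin{proof}
By the universal property of the cone over $M_n$, we may assume that $A$ and $B$ both equal $\{f \in C([0,1],M_n) \mid f(0) \in \C 1\}$ and that $\alpha(x)(t) = \beta(x)(t) = tx$. Then $A \otimes B$ consists of the continuous functions $[0,1]^2 \to M_n \otimes M_n$ with values in $M_n \otimes 1$ at the points $(s,0)$ and in $1 \otimes M_n$ at the points $(0,t)$. Take a path $(w_\lambda)_{0 \le \lambda \le 1}$ of unitaries in $M_n \otimes M_n$ from $1$ to the flip, and put
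\[ \gamma(x)(s,t) = (s+t-st)\, w_{t/(s+t)} (x \otimes 1) w_{t/(s+t)}^*, \qquad \gamma(x)(0,0)=0. \qedhere \]
\end{proof}

\begin{proposition} \label{prop:powers}
Let $E$ be a unital, simple, infinite dimensional \Cs, and let $n \in \N$. There are $N \in \N$ and $x \in W(E^{\otimes N})$ with $\cl{1} \le nx \le 2\cl{1}$.
\end{proposition}

\begin{proof}
Take an order zero map $\psi \colon M_n \to E$ of norm one, and put
\[ g = 1-\widehat\psi(1), \qquad z_r = \big(\psi(e_{rr})-\tfrac12\big)_+ \quad (r=1,\dots,n). \]
The elements $g,z_1,\dots,z_n$ are pairwise orthogonal, and the $z_r$ are non-zero and mutually Cuntz equivalent. By simplicity we can write $1 = \sum_{c=1}^m v_c^*z_1v_c$. With $g_c = g^{1/2}v_c^*z_1v_cg^{1/2}$ we obtain
\[ g = g_1+\dots+g_m, \qquad g_c \precsim z_1. \]

Put $N=m^2$, and let $T$ range over the subsets of $\{1,\dots,N\}$ with $1 \le |T| \le m$. Let $g_T \in E^{\otimes N}$ be the elementary tensor with $g_{|T|}$ at the positions in $T$ and $g$ elsewhere. Let $z_{r,T}$ be the one with $z_r$ at the positions in $T$ and $g$ elsewhere. Then $g_T \precsim z_{1,T}$.

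Expand $g^{\otimes N}$ as the sum of the terms $g_{c_1} \otimes \dots \otimes g_{c_N}$. The element $g_T$ is the sum of those terms for which $c_i = |T|$ for all $i \in T$. In any string $(c_1,\dots,c_N)$ some value $c$ occurs at least $m$ times, hence at least $c$ times. So every term occurs in some $g_T$, and $g^{\otimes N} \le \sum_T g_T$. Setting $w = \sum_T \cl{z_{1,T}}$, we conclude that $\cl{g^{\otimes N}} \le w$. The elements $z_{r,T}$ belonging to different pairs $(r,T)$ are orthogonal, and $\cl{z_{r,T}} = \cl{z_{1,T}}$. Hence $nw \le \cl{1}$.

Repeated use of Lemma~\ref{lm:glue} gives an order zero map $\gamma \colon M_n \to E^{\otimes N}$ with $1-\gamma(1) = g^{\otimes N}$. With $y = \cl{\gamma(e_{11})}$ we have $ny \le \cl{1} \le ny+w$. Thus $x=y+w$ is as required.
\end{proof}

\begin{corollary} \label{cor:div}
Let $\D$ be a unital simple \Cs{} with $\D \cong \D \otimes E$ for some unital infinite dimensional \Cs{} $E$. Then the unit of $\D$ is boundedly divisible.
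\end{corollary}

\begin{proof}
The algebra $E$ is simple because $\D \otimes E$ is, and $E^{\otimes N}$ embeds unitally into $\D \otimes E^{\otimes N} \cong \D$ for every $N$.
\end{proof}

\section{Uniform property $\Gamma$ for tensor products}
\label{sec:gamma}

This section is the technical core of the paper, and simplicity plays no role in it. A \emph{partition of unity} is a finite family of positive elements with sum $1$. The important feature of the first lemma is that $L$ does not depend on $k$.

\begin{lemma} \label{lm:partition}
Let $A$ be unital and nuclear with boundedly divisible unit. Let $U \subseteq A$ be a finite set of unitaries, and let $\ep>0$. There is $L>0$ such that for every $k \in \N$ there is a partition of unity $P_1,\dots,P_k$ in $A$ satisfying
\[ d_\tau(P_i) \le L/k, \qquad \sum_{i=1}^k \|u^*P_iu-P_i\|_1 \le \ep \]
for all $\tau \in T(A)$ and $u \in U$.
\end{lemma}

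\begin{proof}
Choose unital completely positive maps $\psi \colon A \to M_n$ and $\varphi \colon M_n \to A$ with $\|\varphi\psi(u)-u\| \le \ep^2/8$ for $u \in U$. The entries of the square root of $(\varphi(e_{ij})) \in M_n(A)^+$ form a column $X \in M_{n^2,1}(A)$ with $\varphi(x) = X^*(x \otimes 1_n)X$. Dilate each contraction $\psi(u)$ to a unitary in $M_{2n}$, and extend $X$ by zeros. With $l=2n^2$, this gives a column $X \in M_{l,1}(A)$ with $X^*X=1$ and \emph{scalar} unitary matrices $w_u \in M_l$ with $\|X^*w_uX-u\| \le \ep^2/8$. Consequently
\[ \|w_uX-Xu\|^2 = \|2-X^*w_u^*Xu-u^*X^*w_uX\| \le \ep^2/4. \]

Let $K$ be as in Definition~\ref{def:div}, and put $L=lK$. Given $k$, choose a positive matrix $a$ over $A$ with $\cl{1} \le k\cl{a} \le K\cl{1}$. As $1$ is a projection, there are columns $v_1,\dots,v_k$ with $\sum_i v_i^*av_i = 1$. The elements $p_i = v_i^*av_i$ form a partition of unity with $d_\tau(p_i) \le K/k$. Put
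\[ \tilde p_i = 1_l \otimes p_i \in M_l(A), \qquad P_i = X^*\tilde p_iX. \]
This is a partition of unity, and $d_\tau(P_i) \le l\,d_\tau(p_i) \le L/k$.

For columns $Y$ and $Y'$, the Cauchy--Schwarz inequality gives
\[ \sum_i \|Y^*\tilde p_iY'\|_1 \le \sum_i \tau(Y^*\tilde p_iY)^{1/2}\,\tau(Y'^*\tilde p_iY')^{1/2} \le \|Y\|\,\|Y'\|. \]
Since $w_u$ commutes with $\tilde p_i$, we have $P_i = (w_uX)^*\tilde p_i(w_uX)$, while $u^*P_iu = (Xu)^*\tilde p_i(Xu)$. Therefore $\sum_i \|u^*P_iu-P_i\|_1 \le 2\|w_uX-Xu\| \le \ep$.
\end{proof}

In the next two lemmas $M \in \N$ and $L>0$ are fixed, and $f(i,j)$, for $1 \le i,j \le k$, are independent random variables, uniformly distributed on $\{1,\dots,M\}$. Expectation is denoted by $\E$. Let $\Sigma_k$ be the set of $k \times k$ matrices with non-negative entries in which every row and every column has sum at most $L/k$.

\begin{lemma} \label{lm:random}
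Let $c,c' \colon \{1,\dots,M\} \to \R$ and $\eta>0$. For $S,T \in \Sigma_k$ put
\[ \Phi_{S,T} = \sum_{i,i',j,j'} S_{ii'}T_{jj'}\,c(f(i,j))\,c'(f(i',j')). \]
With probability tending to $1$ as $k \to \infty$, we have $|\Phi_{S,T}-\E\,\Phi_{S,T}| \le \eta$ for all $S,T \in \Sigma_k$.
\end{lemma}

\begin{proof}
By the substochastic version of Birkhoff's theorem \cite{Mirsky}, $\Sigma_k$ is the convex hull of the matrices $(L/k)\sigma$, where $\sigma$ is a partial permutation matrix. There are at most $(k+1)^k$ of these. As $\Phi_{S,T}-\E\,\Phi_{S,T}$ is bilinear in $(S,T)$, it suffices to consider $S$ and $T$ of this form.

Then each $f(i,j)$ occurs in at most two terms with non-zero coefficient. Choose $R>0$ with $R \ge \|c\|_\infty\|c'\|_\infty$. Changing one variable changes $\Phi_{S,T}$ by at most $4RL^2/k^2$. There are $k^2$ variables, so by McDiarmid's inequality \cite{McD} a deviation larger than $\eta$ has probability at most $2\exp(-\eta^2k^2/(8R^2L^4))$. Hence the probability of failure is at most
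\[ 2(k+1)^{2k}\exp\big(-\eta^2k^2/(8R^2L^4)\big), \]
which tends to $0$.
\end{proof}

\begin{lemma} \label{lm:concentration}
Let $A$ and $B$ be unital \Cs s. For each $k$, let $(P_i)_{i=1}^k$ and $(P'_j)_{j=1}^k$ be partitions of unity in $A$ and $B$ on whose members all traces are at most $L/k$. Let $g_1,\dots,g_M \in C([0,1],\R)$ vanish at $0$ and be linear near $0$, and put
\[ y = \sum_{i,j} g_{f(i,j)}(P_i \otimes P'_j). \]
Let $u = v \otimes v'$ be a tensor product of unitaries, $a = a_1 \otimes a_2$ a tensor product of positive contractions, and $\eta>0$. With probability tending to $1$ as $k \to \infty$, all product traces $\tau$ on $A \otimes B$ satisfy
\[ |\tau(ay)-\E\,\tau(ay)| \le \eta, \qquad |\tau(u^*yuy)-\E\,\tau(u^*yuy)| \le \eta. \]
\end{lemma}

\begin{proof}
The functions $g_r(t)/t$ are continuous on $[0,1]$, and so bounded by some $R$. Since $\sum_{i,j}P_i \otimes P'_j = 1$, we have $\|y\| \le R$. For $\theta>0$ there are real polynomials $q_r$ with $|g_r(t)-q_r(t)| \le \theta t$ on $[0,1]$. Replacing each $g_r$ by $q_r$ changes $y$ by at most $\theta$ in norm, whatever $k$ and $f$ are. It is therefore enough to treat polynomials $g_r(t) = \sum_{\alpha=1}^d c_\alpha(r)t^\alpha$.

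For $\tau = \tau_1 \otimes \tau_2$, the number $\tau(u^*yuy)$ is now a sum of $d^2$ expressions of the form $\Phi_{S,T}$, one for each pair $(\alpha,\beta)$. Here $c=c_\alpha$, $c'=c_\beta$, and
\[ S_{ii'} = \tau_1\big(v^*P_i^\alpha v\,P_{i'}^\beta\big), \qquad T_{jj'} = \tau_2\big(v'^*(P'_j)^\alpha v'\,(P'_{j'})^\beta\big). \]
The entries of $S$ are non-negative. As $\sum_{i'}P_{i'}^\beta \le 1$, the $i$th row of $S$ has sum at most $\tau_1(P_i^\alpha) \le L/k$. The columns and the matrix $T$ are treated in the same way, so $S,T \in \Sigma_k$. Similarly, $\tau(ay)$ is a sum of $d$ such expressions, with $c=c_\alpha$, $c'=1$, and with diagonal matrices $S_{ii} = \tau_1(a_1P_i^\alpha)$ and $T_{jj} = \tau_2(a_2(P'_j)^\alpha)$. Now apply Lemma~\ref{lm:random} finitely many times, with $\eta/d^2$ in place of $\eta$.
\end{proof}

We shall use Connes' joint distribution of two self-adjoint elements $a$ and $b$ with respect to a trace \cite{Connes}. This is the probability measure $\mu$ on the product of their spectra that comes from left multiplication by $a$ and right multiplication by $b$ in the GNS space. For real continuous functions $G$ and $H$ it satisfies
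\begin{equation} \label{eq:joint}
\|G(a)-H(b)\|_2^2 = \int |G(s)-H(t)|^2 \, d\mu(s,t).
\end{equation}

\begin{proposition} \label{prop:rounding}
Let $A$ and $B$ be unital nuclear \Cs s with traces and with boundedly divisible units. Let $0<\delta<1$, let $F \subseteq A \otimes B$ be a finite set of contractions, and let $\ep>0$. There is a positive contraction $h \in A \otimes B$ such that
\[ \|[h,a]\|_2 \le \ep, \qquad \tau(h-h^2) \le 2\delta^{3/2}, \qquad |\tau(ah)-\delta\tau(a)| \le 3\delta^{3/2} \]
for all $a \in F$ and $\tau \in T(A \otimes B)$.
\end{proposition}

\begin{proof}
Choose a finite set $U$ of tensor products $v \otimes v'$ of unitaries and a finite set $V$ of tensor products $a_1 \otimes a_2$ of positive contractions. We require that both contain $1$, and that each element of $F$ is within distance $\min\{\ep,\delta^{3/2}\}/6$ of the span of $U$ and of the span of $V$. Let $0<\eta \le \delta^2/6$. We claim that there is $y \in (A \otimes B)^+$ such that, for all traces $\tau$ and all $a \in V$ and $u \in U$,
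\begin{equation} \label{eq:claim}
\begin{aligned}
|\tau(ay)-\delta\tau(a)| &\le 2\eta, \qquad & \tau(y^2) &\le \delta+\delta^2+\eta, \\
\|u^*yu-y\|_2^2 &\le 11\eta, & d_\tau(y) &\le \delta+\eta.
\end{aligned}
\end{equation}

Apply Lemma~\ref{lm:partition} to $A$ and to $B$, with tolerance $\eta^2$ and with the tensor factors of the elements of $U$. We get a common constant $L$ and, for each $k$, partitions of unity $(P_i)$ and $(P'_j)$. For $\nu=(i,j)$ write $P_\nu = P_i \otimes P'_j$. For a product trace $\tau$ and $u \in U$ we have
\begin{equation} \label{eq:Pnu}
\sum_\nu d_\tau(P_\nu) \le L^2, \qquad \sum_\nu \|u^*P_\nu u-P_\nu\|_1 \le 2\eta^2.
\end{equation}
Fix an integer $M \ge L^2/\eta$, and put $g_r(t) = \min\{(M\delta t-r)_+,1\}$ for $r=0,1,\dots,M$ and $t \in [0,1]$. These functions are increasing, $g_{r-1}=1$ wherever $g_r>0$, and
\[ \frac1M\sum_{r=1}^M g_{r-1}(t) = \delta t, \qquad \frac1M\sum_{r=1}^M g_r(t) = \Big(\delta t-\frac1M\Big)_+ . \]
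In particular,
\begin{equation} \label{eq:lip}
\frac1M\sum_{r=1}^M |g_r(s)-g_r(t)|^2 \le \frac1M\sum_{r=1}^M |g_r(s)-g_r(t)| \le |s-t|.
\end{equation}
With $f$ random as above, define
\[ Q_\nu = g_{f(\nu)}(P_\nu), \qquad y = \sum_\nu Q_\nu, \qquad y' = \sum_\nu g_{f(\nu)-1}(P_\nu). \]
For every trace $\tau$ we have $d_\tau(y) \le \sum_\nu d_\tau(Q_\nu) \le \tau(y')$.

We compute expectations for a fixed product trace $\tau$. First, $\E\,y' = \delta 1$. The element $\bar y = \E\,y = \sum_\nu (\delta P_\nu-1/M)_+$ satisfies
\[ 0 \le \bar y \le \delta 1, \qquad \tau(\delta 1-\bar y) \le \frac1M\sum_\nu d_\tau(P_\nu) \le \eta. \]
Hence $|\tau(a\bar y)-\delta\tau(a)| \le \eta$ for $a \in V$. Also $\|\delta 1-\bar y\|_2^2 \le \eta$, and so $\|u^*\bar yu-\bar y\|_2^2 \le 4\eta$. Independent random vectors $\xi_\nu$ in a Hilbert space satisfy $\E\|\sum \xi_\nu\|^2 \le \|\sum \E\,\xi_\nu\|^2+\sum \E\|\xi_\nu\|^2$. As $Q_\nu^2 \le Q_\nu$, this gives
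\[ \E\,\tau(y^2) \le \tau(\bar y^2)+\tau(\bar y) \le \delta^2+\delta. \]
Next let $\mu_\nu$ be the joint distribution of $u^*P_\nu u$ and $P_\nu$. By \eqref{eq:joint}, \eqref{eq:lip} and the Cauchy--Schwarz inequality,
\begin{align*}
\sum_\nu \E\|u^*Q_\nu u-Q_\nu\|_2^2 &\le \sum_\nu \int |s-t|\,d\mu_\nu \\
&\le \Big(\sum_\nu \int (\sqrt s+\sqrt t)^2\,d\mu_\nu\Big)^{1/2}\Big(\sum_\nu \|u^*P_\nu^{1/2}u-P_\nu^{1/2}\|_2^2\Big)^{1/2}.
\end{align*}
The first sum on the right is at most $4\sum_\nu \tau(P_\nu)=4$. The second is at most $2\eta^2$, by the Powers--St\o rmer inequality $\|a^{1/2}-b^{1/2}\|_2^2 \le \|a-b\|_1$ and \eqref{eq:Pnu}. The product is thus at most $3\eta$, and by independence
\[ \E\|u^*yu-y\|_2^2 \le 4\eta+3\eta = 7\eta. \]

Neither $L$ nor $M$ depends on $k$, so Lemma~\ref{lm:concentration} applies to $y$ and to $y'$. For large $k$ there is therefore one choice of $f$ for which $\tau(y')$, $\tau(ay)$ and $\tau(u^*yuy)$ are within $\eta$ of their expectations, for all $a \in V$, all $u \in U$ and all product traces $\tau$. Note that $\|u^*yu-y\|_2^2 = 2\tau(y^2)-2\tau(u^*yuy)$. So the first three inequalities of \eqref{eq:claim}, and also $\tau(y') \le \delta+\eta$, hold for product traces. Each defines a closed convex set of traces, so they hold for all traces. This proves the claim.

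Put $h=\min\{y,1\}$. Fix a trace $\tau$, and let $s$ be the support projection of $y$ in the von Neumann algebra generated by the GNS representation. By \eqref{eq:claim},
\[ \|y-s\|_2^2 = \tau(y^2)-2\tau(y)+d_\tau(y) \le \delta^2+6\eta \le 2\delta^2. \]
Since $y-s$ is supported on $s$, and $\tau(s) \le 2\delta$, it follows that $\|y-s\|_1 \le 2\delta^{3/2}$. Both $h-h^2$ and $y-h$ are positive and dominated by $|y-s|$. Hence
\[ \tau(h-h^2) \le 2\delta^{3/2}, \qquad \|y-h\|_1 \le 2\delta^{3/2}. \]
By \eqref{eq:joint} we also have $\|[h,u]\|_2 \le \|[y,u]\|_2 \le (11\eta)^{1/2}$ for $u \in U$. Finally, $\tau(y) \le 2$. By the choice of $U$ and $V$, a sufficiently small $\eta$ therefore gives $\|[h,a]\|_2 \le \ep$ and $|\tau(ay)-\delta\tau(a)| \le \delta^{3/2}$ for all $a \in F$ and all traces. The proposition follows.
\end{proof}

\noindent The errors above are of smaller order than $\delta$. We can thus afford to repeat the construction $1/\delta$ times.

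\begin{theorem} \label{thm:gamma}
Let $A$ and $B$ be unital, separable, nuclear \Cs s with traces and with boundedly divisible units. Then $A \otimes B$ has uniform property $\Gamma$.
\end{theorem}

\begin{proof}
Write $D = A \otimes B$, let $n \ge 2$, and put $\delta=1/n$. For every separable sub-\Cs{} $S \subseteq D^\omega$ there is a positive contraction $h \in D^\omega \cap S'$ such that
\begin{equation} \label{eq:h}
\tau(h-h^2) \le 2\delta^{3/2}, \qquad |\tau(ah)-\delta\tau(a)| \le 3\delta^{3/2}\|a\|
\end{equation}
for all $a \in S$ and all limit traces $\tau$. Indeed, lift a dense sequence in the unit ball of $S$ to contractions in $\ell^\infty(D)$. The $m$th coordinate of $h$ is obtained from Proposition~\ref{prop:rounding}, applied with $\ep=1/m$ to the $m$th coordinates of the first $m$ lifts.

Choose $h_1,\dots,h_n$ successively in this way, using $S = C^*(D,h_1,\dots,h_{j-1})$ for $h_j$. They commute with each other and with $D$. Put $q = \prod_{j=1}^n (1-h_j)$. Then $0 \le q-q^2 \le q\sum_j h_j \le \sum_j (h_j-h_j^2)$. Using \eqref{eq:h} once for each $j$, we obtain
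\[ \tau(q-q^2) \le 2n^{-1/2}, \qquad |\tau(aq)-(1-1/n)^n\tau(a)| \le 3n^{-1/2}\|a\| \]
for $a \in D$ and all limit traces $\tau$. Let $n \to \infty$. A diagonal sequence argument yields a projection $p \in D^\omega \cap D'$ with $\tau(ap) = \exp(-1)\tau(a)$ for all such $a$ and $\tau$. Now apply Theorem~\ref{thm:CETW}(i).
\end{proof}

\section{Self-absorbing \Cs s are $\cZ$-stable}
\label{sec:stable}

Uniform property $\Gamma$ provides central order zero maps whose defect is small in trace. For $\cZ$-stability the defect must be small in the Cuntz semigroup. One more tensor factor with divisible unit bridges this gap, by the mechanism that R\o rdam used in \cite{Ror04} to derive comparison from $\cZ$-stability.

\begin{proposition} \label{prop:two}
Let $A$ and $B$ be unital, simple, separable, nuclear \Cs s. Suppose that $A$ has uniform property $\Gamma$ and that the unit of $B$ is boundedly divisible. Then $A \otimes B$ is $\cZ$-stable.
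\end{proposition}

\begin{proof}
We verify the condition of Theorem~\ref{thm:HO}. Let $n$, $F \subseteq A \otimes B$, $\ep$ and $b$ be as there, and let $K$ be the constant of Definition~\ref{def:div} for $B$. By Lemma~\ref{lm:glimm}(ii) there are non-zero positive elements with $b_1 \otimes b_2 \precsim b$. As $B$ is simple, $\cl{1_B} \le m\cl{b_2}$ for some $m$. By Lemma~\ref{lm:glimm}(i) there is a non-zero positive contraction $c \in A$ with $Km\cl{c} \le \cl{b_1}$. Thus
\begin{equation} \label{eq:slice}
K\cl{c \otimes 1_B} \le Km\cl{c \otimes b_2} \le \cl{b_1 \otimes b_2} \le \cl{b}.
\end{equation}
The number $\rho = \min_{\tau \in T(A)}\tau(c)$ is positive, since $A$ is simple.

Take order zero maps $\psi_j \colon M_n \to A$ as in Theorem~\ref{thm:CETW}(ii). The maps $\widehat\psi_j$ are asymptotically central as well. Fix $j$ so large that $\psi = \widehat\psi_j \otimes 1_B$ satisfies $\|[\psi(x),a]\| \le \ep\|x\|$ for $x \in M_n$ and $a \in F$, and that $e = 1-\psi_j(1)$ satisfies $\tau(e)<\rho/4$ for all $\tau \in T(A)$. Then
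\[ d_\tau\big((e-\tfrac14)_+\big) \le 4\tau(e) < d_\tau(c), \qquad \tau \in T(A). \]
The algebra $A \otimes M_{2^\infty}$ is simple, exact and $\cZ$-stable, so it has strict comparison by traces \cite[Corollary~4.6]{Ror04}. Hence $(e-\frac14)_+ \otimes 1 \precsim c \otimes 1$ in $A \otimes M_{2^\infty}$. It follows that for some $k$ there is $r \in A \otimes M_k$ with $\|r^*(c \otimes 1_k)r-(e-\frac14)_+ \otimes 1_k\|<\frac14$. Writing $z = \cl{(e-\frac12)_+}$, we obtain $kz \le k\cl{c}$ in $W(A)$.

For this $k$, choose $x \in W(B)$ with $\cl{1_B} \le kx \le K\cl{1_B}$. By \eqref{eq:hat} and \eqref{eq:slice},
\[ \cl{1-\psi(1)} = z \otimes \cl{1_B} \le k(z \otimes x) \le k(\cl{c} \otimes x) \le K\cl{c \otimes 1_B} \le \cl{b}. \qedhere \]
\end{proof}

\begin{theorem} \label{thm:three}
Let $A_1$, $A_2$ and $A_3$ be unital, simple, separable, nuclear \Cs s with boundedly divisible units. Then $A_1 \otimes A_2 \otimes A_3$ is $\cZ$-stable.
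\end{theorem}

\begin{proof}
All three algebras are infinite dimensional, so by Theorem~\ref{thm:kirchberg} we may assume that they have traces. The simple algebra $A_1 \otimes A_2$ has uniform property $\Gamma$ by Theorem~\ref{thm:gamma}, and Proposition~\ref{prop:two} applies to it and $A_3$.
\end{proof}

\begin{theorem} \label{thm:main}
Let $\D \ne \C$ be a unital, simple, separable, nuclear \Cs{} such that $\D \cong \D \otimes \D$. Then $\D \cong \D \otimes \cZ$.
\end{theorem}

\begin{proof}
The algebra $\D$ is infinite dimensional, so its unit is boundedly divisible by Corollary~\ref{cor:div}. Since $\D \cong \D \otimes \D \otimes \D$, the conclusion follows from Theorem~\ref{thm:three}.
\end{proof}

\noindent It is often enough that $\D$ absorbs some other algebra.

\begin{corollary} \label{cor:absorb}
Let $\D$ be unital, simple, separable and nuclear, and suppose that $\D \cong \D \otimes E$ for a unital infinite dimensional \Cs{} $E$. Then $\D$ is $\cZ$-stable provided that $E$ has at most one trace, or has uniform property $\Gamma$, or has boundedly divisible unit.
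\end{corollary}

\begin{proof}
Being a tensor factor of $\D$, the algebra $E$ is simple, separable and nuclear. The unit of $\D$ is boundedly divisible by Corollary~\ref{cor:div}. If $E$ has no trace, use Theorem~\ref{thm:kirchberg}. If it has uniform property $\Gamma$, in particular if it has exactly one trace, apply Proposition~\ref{prop:two} to $E \otimes \D$. In the last case apply Theorem~\ref{thm:three} to $\D \otimes E \otimes E$.
\end{proof}

The compact operators show that Theorem~\ref{thm:main} fails without a unit. The next two examples deal with nuclearity and simplicity. Neither has characters, in contrast with the theorem on infinite tensor powers in \cite{OAI1}.

\begin{example} \label{ex:nonnuclear}
\emph{There is a simple, separable, exact, self-absorbing \Cs{} with a unique trace which is not $\cZ$-stable.} Let $G$ be the group of locally constant functions from the Cantor set in $[0,1]$ to the free group $F_2$, and put $\D = C^*_r(G)$. Then $G \cong G \times G$, so $\D$ is self-absorbing. As an inductive limit of tensor powers of $C^*_r(F_2)$, it is simple and exact and has a unique trace \cite{Powers}.

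If $\D$ were $\cZ$-stable, then the group factor of $G$ would have property $\Gamma$. By \cite{Effros} there would be a conjugation invariant mean on $G \setminus \{1\}$. Send $g \ne 1$ to its value at the least point where it is non-trivial. This map $G \setminus \{1\} \to F_2 \setminus \{1\}$ is equivariant for conjugation by constant functions. We would obtain a conjugation invariant mean on $F_2 \setminus \{1\}$, and there is none.
\end{example}

\begin{example} \label{ex:nonsimple}
\emph{There is a separable, nuclear, self-absorbing \Cs{} which contains a UHF algebra unitally and is not $\cZ$-stable.} Let $Q = \bigotimes_\N M_2$ act on $H = \bigotimes_\N (\C^2,e_1)$, and put $B = Q+\mathcal K(H)$. A bijection from $\N$ to $\N \sqcup \N$ induces a unitary $w \colon H \to H \otimes H$ with $wQw^* = Q \otimes Q$. So $\varphi = \mathrm{Ad}\,w$ embeds $B$ unitally into $B \otimes B$. Let $\D$ be the limit of
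\[ B \xrightarrow{\ \varphi\ } B^{\otimes 2} \xrightarrow{\ \varphi^{\otimes 2}\ } B^{\otimes 4} \xrightarrow{\ \varphi^{\otimes 4}\ } \cdots . \]
The tensor square of this sequence is the same sequence without its first term, whence $\D \cong \D \otimes \D$. Each connecting map takes the ideal of compact operators onto the next one. Thus $\D$ has an ideal isomorphic to $\mathcal K(H)$, and cannot be $\cZ$-stable, since $\cZ$-stability passes to ideals \cite{TW}.
\end{example}

In Theorem~\ref{thm:three} one factor is not enough: Villadsen algebras of the first type contain a UHF algebra unitally, and need not be $\cZ$-stable \cite{Vil,TWVI}. By Proposition~\ref{prop:two} and Theorem~\ref{thm:kirchberg}, two factors are enough if one of them has uniform property $\Gamma$ or has no trace. We have not been able to settle the remaining case.

\begin{question}
Is $A \otimes B$ always $\cZ$-stable when $A$ and $B$ are unital, simple, separable and nuclear with boundedly divisible units? Does such an $A$, if it has traces, already have uniform property $\Gamma$?
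\end{question}

\section{Characterizing the Jiang--Su algebra without strong self-absorption}
\label{sec:char}

We now return to the descriptions of $\cZ$ in \cite{RW}. Let $\mathcal S$ be the class of simple, separable, nuclear, self-absorbing \Cs s. It contains all strongly self-absorbing \Cs s \cite{TW}. Condition (ii) below weakens the hypotheses of \cite[Theorem~5.5]{RW}, condition (iii) weakens those of \cite[Theorem~7.6]{RW}, and condition (iv) extends the minimality property of \cite{Win} to all of $\mathcal S$.

\begin{theorem} \label{thm:char}
For a unital \Cs{} $\D$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\D \cong \cZ$.
\item[(ii)] $\D \cong \D \otimes E$ for some unital \Cs{} $E \ne \C$, and $\D \otimes B \cong B$ for $B=M_{2^\infty}$ and for $B=M_{3^\infty}$.
\item[(iii)] $\D$ belongs to $\mathcal S$, has a unique trace, and is $KK$-equivalent to $\C$.
\item[(iv)] $\D$ belongs to $\mathcal S$, and $A \otimes \D \cong A$ for all $A$ in $\mathcal S$.
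\end{enumerate}
\end{theorem}

\begin{proof}
By \cite{JS}, $\cZ$ satisfies (iii), it satisfies (ii) with $E=\cZ$, and it is absorbed by all UHF algebras. It satisfies (iv) by Theorem~\ref{thm:main}.

(iv) $\Rightarrow$ (i). We have $\cZ \otimes \D \cong \cZ$ by assumption, and $\cZ \otimes \D \cong \D$ by Theorem~\ref{thm:main}.

(iii) $\Rightarrow$ (i). The algebra $\D$ satisfies the UCT, and $K_0(\D) \cong \Z$ and $K_1(\D)=0$. Let $n \in \Z$ be the class of the unit. It is non-zero because $\D$ has a trace. By the K\"unneth formula, the unit of $\D \otimes \D$ has class $n^2$, so $n^2 = \pm n$ and $n = \pm1$. Now use Theorems~\ref{thm:main} and~\ref{thm:class}.

(ii) $\Rightarrow$ (i). Both $\D$ and $E$ are tensor factors of $M_{2^\infty}$. So they are simple, separable and nuclear, and each has a unique trace.

For $p=2,3$ we have $K_*(\D) \otimes \Z[1/p] \cong K_*(M_{p^\infty})$, with the unit going to the unit. Hence $K_1(\D)$ is a $p$-primary torsion group, and so are the kernel and the cokernel of the map $\Z \to K_0(\D)$, $1 \mapsto [1]$. As this holds for two different primes, all three groups vanish. Thus $(K_0(\D),[1],K_1(\D)) \cong (\Z,1,0)$.

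To check the UCT, consider the generalized dimension drop algebra $Z_{2^\infty,3^\infty}$ of \cite{RW}, which is $KK$-equivalent to $\C$. Its tensor product with $\D$ is $KK$-equivalent to $\D$, and is an extension of $(\D \otimes M_{2^\infty}) \oplus (\D \otimes M_{3^\infty})$ by the suspension of $\D \otimes M_{6^\infty}$. These algebras satisfy the UCT by (ii), and hence so does $\D$.

If $E$ were finite dimensional, it would be $M_n$ for some $n \ge 2$, and $[1]$ would be divisible by $n$ in $K_0(\D)$. So $E$ is infinite dimensional, and $\D$ is $\cZ$-stable by Corollary~\ref{cor:absorb}. Theorem~\ref{thm:class} completes the proof.
\end{proof}

\begin{remarks} \label{rem:final}
The class $\mathcal S$ contains stably finite algebras which are not infinite tensor powers. Let $\D$ be the unital, simple, $\cZ$-stable AH algebra with a unique trace and with $(K_0,[1],K_1) = (\Z[1/2],1,\Z[1/2]/\Z)$. The K\"unneth formula and classification \cite{CGSTW} give $\D \cong \D \otimes \D$. On the other hand, $[1]$ is divisible by every power of $2$, so the embeddings $\D^{\otimes N} \to \D^{\otimes (N+1)}$ vanish on $K_1$. Thus $K_1(\D^{\otimes\infty})=0$ and $\D \not\cong \D^{\otimes\infty}$, whereas every infinite tensor power is isomorphic to its own infinite tensor power. Theorem~\ref{thm:main} therefore applies to algebras that are out of reach of \cite{Win,DT} and of the tensor power theorem of \cite{OAI1}.

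By Theorem~\ref{thm:main}, the members of $\mathcal S$ have strict comparison \cite{Ror04} and nuclear dimension at most one \cite{CETWW}, and those which satisfy the UCT are classified by $K$-theory and traces \cite{CGSTW}. The equivalence of (i) and (iv) in Theorem~\ref{thm:char} uses neither the UCT nor classification. Conditions (ii) and (iii), like their predecessors in \cite{RW}, imply the UCT. We do not know whether $KK$-equivalence in (iii) can be weakened to an isomorphism of $K$-groups; this is open even for strongly self-absorbing algebras.
\end{remarks}

\end{document}
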